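# Finite-time curvature blow-up for two-dimensional gravity water waves under a small smooth surface pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two-dimensional irrotational gravity water waves, without surface tension, that start from rest and develop infinite curvature in finite time. They are driven by an air pressure that is $C^\infty$ in space and time up to and including the singular time, and arbitrarily small in any prescribed $C^N$ norm. The surface remains a graph of small slope, and the Taylor coefficient remains close to its hydrostatic value. The limiting surface is $C^1$ but not $C^{1+s}$ for any $s>0$.

## 1. Introduction

Consider an ideal irrotational fluid in $\{y<\eta(x,t)\}$, $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, with unit density and gravity, infinite depth and no surface tension. On the surface, the fluid pressure $P$ equals a prescribed air pressure $p(x,t)$. The velocity is $\mathbf v=\nabla\Psi$, where $\Psi$ is harmonic, $\mathbf v\to0$ as $y\to-\infty$, and
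$$\eta_t+\Psi_x\eta_x=\Psi_y,\qquad \Psi_t+\tfrac12|\nabla\Psi|^2+\eta+p=0\qquad\text{on }y=\eta. \tag{1.1}$$

**Theorem 1.** *For every $N\ge1$ and $\delta_0>0$ there are $T<\infty$, a pressure $p\in C^\infty(\mathbb T\times[0,T])$ with $\|p\|_{C^N}\le\delta_0$, and a smooth solution of (1.1) on $[0,T)$ with the following properties. Write $V=\mathbf v|_{y=\eta}$.*

1. *$\eta$, $\mathbf v$ and $p$ vanish for $t$ near $0$.*
2. *For all $t<T$,*
$$\|\eta\|_{C^1}+\|V\|_{C^{1/2}}+\|-\partial_{\mathbf n}P-1\|_{L^\infty}\le\delta_0 .$$
3. *$\eta$, $\eta_x$ and $V$ converge uniformly as $t\uparrow T$. For every $s>0$, the limits satisfy $\eta(T)\notin C^{1+s}$ and $V(T)\notin C^{1/2+s}$.*

*In particular, the maxima of the curvature and of $|\nabla\mathbf v|$ on the surface tend to infinity as $t\uparrow T$.*

Adding a variable gives the same result for doubly periodic three-dimensional waves.

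### Previous results

Smooth data give smooth solutions for a short time [Wu1]. Kinsey and Wu [KW] found an energy that controls $\nabla \mathbf v$ on the surface and allows angled crests, and Wu [Wu2] proved well-posedness in that class. Such crests are rigid [Ag1]. This leaves the question of whether a smooth surface can become rough. The known singularities are of other kinds.

- In splash and splat singularities [CCFGG, CS], the surface stays locally smooth and intersects itself. In cavity collapse (see [LY]), an enclosed bubble shrinks away.
- The blow-up results of Córdoba–Enciso–Grubic [CEG] and Agrawal [Ag2] start from surfaces that already have corners.
- Carballeira et al. [CCGGP] obtain self-similar corner formation from locally smooth data asymptotic to an infinite wedge. Their solutions are driven by surface tension.

For gravity waves with constant vorticity, Langella–Maspero–Murgante–Terracina [LMMT] prove large but finite growth of Sobolev norms. Liu and Pego [LP] survey the open problem of local singularities from smooth data without surface tension.

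To my knowledge, Theorem 1 is the first loss of local regularity for gravity water waves from smooth finite-energy data, with or without smooth forcing. It shows that small slope, small velocity and the strong Taylor condition do not prevent blow-up under a smooth pressure.

The theorem has two limitations. The pressure is not zero, so the unforced problem remains open. The limiting surface has the critical scaling of Stokes' corner, but it has no corner.

### Idea of the proof

We add layers of increasing frequency, each amplified by the preceding one. This strategy is due to Córdoba and Martínez-Zoroa [CM]; see [ABC, OA] for later developments. Those works amplify vorticity or density gradients in the bulk, which are absent here.

Our amplifier is a sink of the flow of surface particles. A wave packet placed in a sink is shortened exponentially, and it steepens by conservation of wave action [Wh]. A resonant transport term also drives the growth in [LMMT], where it is quadratic and requires vorticity. Three observations make our mechanism reproduce itself.

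- Three irrotational waves with frequencies $\omega_1+\omega_2=\omega_3$ produce a nonzero *cubic* Stokes drift, which is steady and has sinks.
- Two such triples can steer six particles to any prescribed ordered positions. Six new packets, compressed near these particles, can therefore meet as two resonant triples.
- The resonance can be maintained by shaping one envelope in each triple, using Stokes' nonlinear frequency correction.

Each layer is built to a high finite order, and the pressure absorbs the error. No stability estimate is needed.

## 2. Conformal variables

From now on the singular time is $t=0$. We write $f\approx g$ if $f\lesssim g\lesssim f$.

A function of $\alpha\in\mathbb T$ is *holomorphic* if it has only the modes $e^{-ik\alpha}$, $k\ge0$. For real $f$, let $\mathcal Hf$ be the holomorphic function with imaginary part $f$ and real part of mean zero.

We use the variables of [Wu1, HIT]. The surface is $Z=\alpha+W$ and the complex potential is $Q$, with $W,Q$ holomorphic. The conjugate velocity is $R=Q_\alpha/Z_\alpha$, and $x=\operatorname{Re}Z$. If $|W_\alpha|\le\frac12$, then (1.1) is equivalent to
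$$\operatorname{Im}(Z_t\bar Z_\alpha+Q_\alpha)=0,\qquad \operatorname{Re}(Q_t-RZ_t)+\tfrac12|R|^2+\operatorname{Im}Z+p(x,t)=0. \tag{2.1}$$
The function $b=(\bar R-Z_t)/Z_\alpha$ is real, and surface particles follow the *trajectories* $\dot X=b(X,t)$. With $D=\partial_t+b\partial_\alpha$ we have $DZ=\bar R$ and $(D+b_\alpha)\partial_\alpha=\partial_\alpha D$.

Differentiating the second equation of (2.1) in $\alpha$ gives, with $A$ real,
$$DR-i+p_x=-\frac{iA}{Z_\alpha},\qquad A=\frac{1-\operatorname{Im}DR}{\operatorname{Re}(1/Z_\alpha)},\qquad -\partial_{\mathbf n}P=\frac{A+p_x\operatorname{Im}Z_\alpha}{|Z_\alpha|}. \tag{2.2}$$
When $p=0$, $A$ is the quantity $A_1$ of [KW]. Put $m=|Z_\alpha|^2$ and $c=(A/m)^{1/2}$.

### States

A *state* is a smooth holomorphic function $W^\circ$ on $\mathbb T\times(-\infty,0]$ that vanishes for very negative $t$ and has $|W^\circ_\alpha|\le\frac12$. Let $W$ be $W^\circ$ plus the imaginary function of $t$ that makes the mass $\int x_\alpha\operatorname{Im}Z\,d\alpha$ vanish. Then
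$$\operatorname{Im}(Z_t\bar Z_\alpha)=(x_\alpha\operatorname{Im}Z)_t-(x_t\operatorname{Im}Z)_\alpha$$
has mean zero. The first equation of (2.1) therefore determines a holomorphic $Q$ of mean zero, and the second defines $p$. Thus *every state is an exact solution with its own pressure*.

We will use the following elementary fact.

**(L)** The functions $Q,R,b,A,p$ arise from $W^\circ$ by a fixed number of derivatives, products, Hilbert transforms, divisions by functions bounded below, and inversion of $\alpha\mapsto x$. These operations are local in time. On states with $C^k$ norms $\lesssim B^k$ for all $k\ge1$, they are Lipschitz from $C^{k+C}$ to $C^k$ with constant $\lesssim B^{C(k+1)}$, where $C$ is absolute. The same bound controls the effect on $Q$ and $p$ of errors in (2.1) and in the two normalizations.

Fix a Schwartz function $\phi(\alpha,t)$ supported in $t\ge0$, with integral one and all higher moments zero. The one-sided time factor exists by [Du]. Let $C_k=\sum_{|j|\le k}\|\partial^j\phi\|_{L^1}$. A state is *$\Lambda$-admissible* if
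$$|W_\alpha|+|A-1|\le\tfrac14,\qquad \|W^\circ\|_{C^k}\le C_k\Lambda^{k/100}\quad(k\ge1).$$
Counting derivatives in the operations above gives, with room to spare,
$$|b|+|R|\lesssim\Lambda,\qquad |D^i\partial_\alpha^jf|\lesssim\Lambda^{i+j}\quad(i+j\ge1),\quad f\in\{Z_\alpha,R,b,A,p(x,t)\}. \tag{2.3}$$

### Perturbations

Replace $(Z,Q,p)$ by $(Z+w,\ Q+Rw+r,\ p+q)$. The new values of $R$ and $b$ are $R+\rho$ and $b'$, where
$$\rho=\frac{r_\alpha+R_\alpha w}{Z_\alpha+w_\alpha},\qquad b'=b+\operatorname{Re}\frac{\bar\rho-Dw}{Z_\alpha+w_\alpha}. \tag{2.4}$$
In (2.1) one may replace $\partial_t$ by $D$. The first equation then becomes
$$\operatorname{Im}\big(Dw(\bar Z_\alpha+\bar w_\alpha)+r_\alpha+R_\alpha w\big)=0.$$
With $\zeta=\operatorname{Im}(w\bar Z_\alpha)$, and using (2.2), the two equations are
$$(D+b_\alpha)\big(\zeta+\tfrac12\operatorname{Im}(w\bar w_\alpha)\big)+\partial_\alpha\big(\operatorname{Im}r-\tfrac12\operatorname{Im}(w\overline{Dw})\big)=0, \tag{2.5}$$
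$$\operatorname{Re}Dr+c^2\zeta+q(x,t)+\mathcal G=0, \tag{2.6}$$
where
$$\mathcal G=\tfrac12|\rho|^2-\operatorname{Re}(\rho Dw)+(p+q)(x+\operatorname{Re}w,t)-(p+q)(x,t)-p_x\operatorname{Re}w .$$
The mass changes by $\int\big(\zeta+\frac12\operatorname{Im}(w\bar w_\alpha)\big)d\alpha$.

## 3. Funnels and the proof of Theorem 1

Fix algebraically independent positive numbers $\omega_1,\omega_2,\omega_4,\omega_5$, and put $\omega_3=\omega_1+\omega_2$ and $\omega_6=\omega_4+\omega_5$. The *stretch factor* of a trajectory $X_j$ is
$$J_j(t)=\exp\Big(-\int_t^0b_\alpha(X_j(s),s)\,ds\Big).$$

**Definition.** A *$(\Lambda,M)$-funnel* consists of a $\Lambda$-admissible state, a rate $\sigma\in[(\log\Lambda)^{-4},\Lambda]$, and trajectories $X_0,\dots,X_6$ with the following property. With
$$d=\Lambda^{-M}/\sigma,\qquad \tau=2(M-40)\sigma^{-1}\log\Lambda,$$
we have, for $1\le j\le6$,
$$X_0(0)-X_j(0)=d/\omega_j,\qquad C_*^{-1}\le e^{\sigma t}J_j(t)\le C_*\quad(-\tau\le t\le0). \tag{3.1}$$

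Here $C_*$ is an absolute constant, fixed in Lemma 5. Let $M_*\ge100$ be a sufficiently large absolute constant.

**Proposition 2.** *Fix $M\ge M_*$. For all large $\Lambda$ there is a $(\Lambda,M)$-funnel, such that $W,R,A-1,p$ tend to zero in every $C^k$ as $\Lambda\to\infty$.*

**Proposition 3.** *Let $M,M'\ge M_*$ and $\Lambda\ge\Lambda_0(M,M')$. Given a $(\Lambda,M)$-funnel with $|W_\alpha|+|A-1|\le\frac18$, there is a $(\Lambda',M')$-funnel with $\Lambda'=\Lambda^{300M}$ and $\tau'\le\Lambda^{-1}$ such that:*

1. *The two states agree for $t\le-\tau$.*
2. *$\|p'-p\|_{C^k}\le\Lambda^{-1}$ for $k\le M/M_*$.*
3. *For every $t$, $\ \|W'-W\|_{C^1}+\|R'-R\|_{C^{1/2}}+\|A'-A\|_{L^\infty}\le\Lambda^{-3}$.*
4. *At $t=0$, on some interval of length at most $\Lambda^{1-2M}$,*
$$\operatorname{osc}\arg Z'_\alpha\ge\Lambda^{-5},\qquad \operatorname{osc}R'\ge\Lambda^{-M-5}.$$

**Proof of Theorem 1.** Start from Proposition 2 with $M_1=NM_*$ and $\Lambda_1$ large, and apply Proposition 3 repeatedly. Take $M_{n+1}=M_n+1$ if $\Lambda_n$ exceeds both $\Lambda_0(M_n,M_n+1)$ and $\Lambda_0(M_n+1,M_n+1)$. Otherwise take $M_{n+1}=M_n$. Then $M_n\to\infty$, and item 3 preserves the smallness hypothesis.

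By item 1, the states stabilize on each set $\{t\le t_0<0\}$. They define a smooth solution for $t<0$ that starts from rest. By item 2, the pressures converge in $C^\infty(\mathbb T\times(-\infty,0])$, and the limit is small in $C^N$. Item 3 and (2.2) give the smallness and uniform convergence asserted in the theorem.

The layers added after step $n$ change $W_\alpha$ and $R$ by at most $2\Lambda_{n+1}^{-3}$. So item 4 holds for the limit, up to a factor $2$. On the corresponding interval, the $C^s$ seminorm of $\arg Z_\alpha(\cdot,0)$ and the $C^{1/2+s}$ seminorm of $R(\cdot,0)$ are both
$$\gtrsim\Lambda_n^{(2M_n-1)s-6}\to\infty .$$
Since $\alpha\mapsto x$ is bi-Lipschitz, assertion 3 follows. A bound on the curvature or on $\nabla\mathbf v$ along a sequence $t\uparrow0$ would make the limiting slope or velocity Lipschitz, so both quantities tend to infinity. Finally, translate time. ∎

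## 4. The model flow and the first funnel

We use two sets $\mathcal K$ of wave numbers.

- **Circle case:** $\mathcal K=\{1,\dots,6\}$, with $\kappa_1=6$.
- **Line case:** $\mathcal K=\{\kappa_1,\kappa_2\}$, with $\kappa_1=2\omega_1\omega_2$ and $\kappa_2=2\omega_4\omega_5$.

Let $\mathcal V$ be the real span of $\cos\kappa z$ and $\sin\kappa z$, $\kappa\in\mathcal K$. The field $v_*=-\kappa_1^{-1}\sin\kappa_1z$ has sinks at $(2\pi/\kappa_1)\mathbb Z$. On $|z|<\pi/\kappa_1$, the coordinate $\Upsilon=(2/\kappa_1)\tan(\kappa_1z/2)$ turns it into $\dot\Upsilon=-\Upsilon$.

**Lemma 4.** *In either case there are sinks $z_1,\dots,z_6$, a closed ball $\mathbb B\subset\mathbb R^6$ centred at $0$, and fields $v_\lambda(\cdot,s)\in\mathcal V$, smooth in $(\lambda,s)\in\mathbb B\times\mathbb R$, with these properties. For $s\notin(-1,0)$, $v_\lambda=v_*$. The flow from $s=-1$ to $s=0$ takes $z_j$ to $\Upsilon^{-1}(\lambda_j-1/\omega_j)$.*

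**Proof.** Let $\mathcal C$ be the set of six-tuples ordered like the numbers $-1/\omega_j$, and of diameter less than $2\pi$ in the circle case. It is convex and invariant under the flows. It contains the target for $\lambda=0$ and a tuple of sinks.

The Lie algebra generated by $\mathcal V$ spans every tangent space of $\mathcal C$. In the circle case this is a Vandermonde determinant. In the line case, use
$$[e^{ikz}\partial_z,e^{ilz}\partial_z]=i(l-k)e^{i(k+l)z}\partial_z$$
and $\kappa_1/\kappa_2\notin\mathbb Q$. The complexified algebra contains $e^{i(k\kappa_1+l\kappa_2)z}\partial_z$ for all integers $k,l\ge1$. Distinct points $z$ give distinct characters of $(k,l)$, and distinct characters are linearly independent.

By the Chow–Rashevskii theorem [AS], any two points of $\mathcal C$ are joined by a finite concatenation of flows. Among concatenations starting at the tuple of sinks, choose one whose endpoint has maximal rank as a function of the durations. The local image is a submanifold. By maximality, all fields of $\mathcal V$ are tangent to it, so the rank is six. Appending fixed flows moves the endpoint to any desired point.

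We may therefore reach all targets near any given one, with durations depending smoothly on the target. Realize each flow by a bump function of $s$. Switching $v_*$ off at the start fixes the sinks. Switching it on at the end composes with a fixed diffeomorphism of $\mathcal C$, which we account for in the target. ∎

Let $C_{\rm mod}$ exceed by $1$ the supremum of $|z|$ on these trajectories.

**Lemma 5.** *Fix $M\ge100$, and let $\sigma,d,\tau$ be as in the definition of a funnel. Let $l>0$ be such that $L=\log(l/d)$ lies in $[\log\Lambda,\sigma\tau-1]$.*

*Suppose we have $\Lambda$-admissible states and coordinates $\alpha=\alpha(z,t)$ on $|z|\le C_{\rm mod}$, $-\tau\le t\le0$, all continuous in $\lambda\in\mathbb B$. Suppose that $|\alpha_z/l-1|\le\mathfrak e$ and that, with $s=\sigma t$, the trajectories solve*
$$\frac{dz}{ds}=v_\lambda(z,s+L)+\mathrm{err},\qquad \|\mathrm{err}\|_{C^2_z}\le\mathfrak e.$$
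*If $\Lambda$ is large and $\mathfrak e\sigma\tau$ is small, one of these states is a $(\Lambda,M)$-funnel.*

**Proof.** Start $X_j$ at $z=z_j$, $s=-\sigma\tau$, and start $X_0$ at $z=0$, $s=-L$. Along each corresponding model trajectory,
$$\int_{s_1}^{s_2}\partial_zv_\lambda\,ds=s_1-s_2+O(1)$$
with an absolute constant. By variation of constants, the true trajectories stay within $O(\mathfrak e)$ of the model ones. They therefore satisfy the same identity. This gives the bound on $J_j$ and fixes $C_*$.

For $s\ge-L$ the field is $-\Upsilon+O(\mathfrak e)$ in $C^1$. So at $s=0$, the $\Upsilon$-coordinates of $X_j$ and $X_0$ differ by $e^{-L}\big(\lambda_j-1/\omega_j+O(\mathfrak e\sigma\tau)\big)$. Both points are near $z=0$, where $\Upsilon'=1$. Hence
$$\big(X_j(0)-X_0(0)\big)/d+1/\omega_j=\lambda_j+o(1),$$
uniformly and continuously on $\mathbb B$. By Brouwer's theorem, the left side vanishes for all $j$ at some $\lambda$. ∎

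**Proof of Proposition 2.** Use the circle case, with $\sigma=(\log\Lambda)^{-4}$ and $l=1$. Write $v_\lambda(z,s+L)=-\operatorname{Re}\sum i\kappa c_\kappa(s)e^{-i\kappa z}$. For $t\ge-\tau$ put
$$W^\circ=\sqrt\sigma\sum_{\kappa=1}^6\Big(e^{-i\alpha}\cos\kappa t+c_\kappa(\sigma t)e^{-i(\kappa+1)\alpha}\sin\kappa t\Big),$$
and cut this off smoothly on $[-\tau-1,-\tau]$. Then $W,R,A-1,p$ are $O(\sqrt\sigma)$ in every $C^k$.

Let $k=W^\circ_t\overline{W^\circ_\alpha}$. Expand $b=\bar Q_\alpha/|Z_\alpha|^2-W_t/Z_\alpha$ to second order. In the coordinate $\xi=\alpha+2\operatorname{Re}W^\circ$, this gives
$$\dot\xi=-\operatorname{Re}(k+\mathcal H\operatorname{Im}k)+O(\sigma^{3/2}).$$
The average of $k$ over a period of the fast time is $\frac\sigma2\sum i\kappa c_\kappa e^{-i\kappa\alpha}$, plus an antiholomorphic function of mean zero, plus $O(\sigma^2)$. The antiholomorphic part does not contribute to $\dot\xi$, and the holomorphic part contributes twice. So the averaged field is $\sigma v_\lambda$.

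One averaging step $z=\xi+O(\sigma)$ gives the hypotheses of Lemma 5 with $\mathfrak e=O(\sqrt\sigma)$. Finally, $\mathfrak e\sigma\tau=O(1/\log\Lambda)$. ∎

## 5. Six waves on a flat background

This section concerns formal power series. Only finite truncations are used later.

Let $K^*=(\omega_1^2,\dots,\omega_6^2)$. Call $n\in\mathbb Z^6$ *positive* if $n\cdot K^*>0$, and *resonant* if $n\cdot\omega=0$. Let $\mathbf e_j$ be the standard basis.

**Lemma 6.** *If $n\ne0$, then $n\cdot K^*\ne0$, and $(n\cdot\omega)^2=n\cdot K^*$ holds only for $n=\mathbf e_1,\dots,\mathbf e_6$. The resonant vectors are the integer combinations of $\mathbf e_3-\mathbf e_1-\mathbf e_2$ and $\mathbf e_6-\mathbf e_4-\mathbf e_5$.*

**Proof.** Put $k_j=n_j+n_3$ for $j=1,2$, and $k_j=n_j+n_6$ for $j=4,5$. Summing over these four indices,
$$n\cdot\omega=\sum k_j\omega_j,\qquad n\cdot K^*=\sum k_j\omega_j^2+2n_3\omega_1\omega_2+2n_6\omega_4\omega_5 .$$
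Algebraic independence gives the first and last claims. Equating coefficients in $(n\cdot\omega)^2=n\cdot K^*$ gives $k_j\in\{0,1\}$, $n_3=k_1k_2$, $n_6=k_4k_5$, and $k_ik_j=0$ for $i\le2$, $j\ge4$. The nonzero solutions are the $\mathbf e_j$. ∎

We use series in $E_j=B_je^{-i\vartheta_j}$ and $\bar E_j$. A monomial proportional to $e^{-in\cdot\vartheta}$ has *harmonic* $n$. For wave numbers $K$ and frequencies $\Omega$, put
$$\partial=K\cdot\partial_\vartheta,\qquad\delta=-\Omega\cdot\partial_\vartheta .$$
Take $W=U$, $Q=S$, $\vartheta=K\alpha-\Omega t$ and $\mathcal R=\partial S/(1+\partial U)$. The left sides of (2.1), without $p$, become
$$\mathcal N_1=\operatorname{Im}\big(\delta U(1+\overline{\partial U})+\partial S\big),\qquad \mathcal N_2=\operatorname{Re}(\delta S-\mathcal R\,\delta U)+\tfrac12|\mathcal R|^2+\operatorname{Im}U .$$
We write the oscillating parts of such a pair as $\operatorname{Im}\sum N_{1,n}e^{-in\cdot\vartheta}$ and $\operatorname{Re}\sum N_{2,n}e^{-in\cdot\vartheta}$, summed over positive $n$. When $\Omega_j=\sqrt{K_j}$, the linear part sends $(U,S)=i(u_n,s_n)e^{-in\cdot\vartheta}$ to
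$$\binom{N_{1,n}}{N_{2,n}}=\mathcal L_n\binom{u_n}{s_n},\qquad \mathcal L_n=\begin{pmatrix}-n\cdot\sqrt K&n\cdot K\\ 1&-n\cdot\sqrt K\end{pmatrix}.$$
For positive $n\notin\{\mathbf e_j\}$, Lemma 6 shows that $\mathcal L_n$ is invertible near $K^*$. For $n=k\mathbf e_j$ with $k\ge2$, it is invertible for all $K_j>0$.

**Lemma 7.** *There are series $U,S$, with imaginary coefficients and only positive harmonics, and real series $\Omega_j$ in the $|E_l|^2$, such that $\mathcal N_1=0$ and $\mathcal N_2$ has only the zero harmonic. They begin*
$$U=i\sum E_j+\cdots,\qquad S=i\sum K_j^{-1/2}E_j+\cdots,$$
$$\Omega_j=K_j^{1/2}+\tfrac12K_j^{5/2}|E_j|^2+\sum_{l\ne j}T_{jl}|E_l|^2+\cdots. \tag{5.1}$$
*Each coefficient depends only on the wave numbers of the waves involved, and is smooth near $K^*$. If it involves only wave $j$, it is smooth for all $K_j>0$.*

**Proof.** Induct on the degree. At each stage $\mathcal N_1$ is the imaginary part, and $\mathcal N_2$ the real part, of a series with real coefficients. In particular, $\mathcal N_1$ has no zero harmonic. Errors with positive harmonic $n\notin\{\mathbf e_j\}$ are removed by $\mathcal L_n^{-1}$.

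For a monomial $|E|^{2k}E_j$, add $is|E|^{2k}E_j$ to $S$ and $o|E|^{2k}$ to $\Omega_j$. This changes the error by $(K_js-o,\ -K_j^{1/2}s-K_j^{-1/2}o)$, an invertible real linear function of $(s,o)$. The recursion restricts to any subset of the waves, which gives the statements on coefficients.

For one wave with $K=1$, we have $S=\Omega U$ and $\operatorname{Im}U+\frac12\Omega^2|1+\partial U|^{-2}=\text{const}$. This gives Stokes' expansion $U=i(E+E^2+\cdots)$, $\Omega^2=1+|E|^2+\cdots$. Scaling gives (5.1). ∎

The particle velocity is the real series $\beta=(\bar{\mathcal R}-\delta U)/(1+\partial U)$. Given a real series $f$, a star denotes the substitution $\vartheta\mapsto\vartheta+Kf$.

**Lemma 8 (cubic drift).** *There are real series $f$ and $\mathcal U$ without constant terms, with coefficients smooth near $K^*$, such that $\mathcal U$ has only resonant harmonics and*
$$\delta f+\mathcal U(1+\partial f)=\beta^*. \tag{5.2}$$
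*At $K=K^*$, the cubic part of $\mathcal U$ is*
$$4\omega_1^2\omega_2^2\omega_3\operatorname{Re}(E_3\bar E_1\bar E_2)+4\omega_4^2\omega_5^2\omega_6\operatorname{Re}(E_6\bar E_4\bar E_5). \tag{5.3}$$

**Proof.** Solve (5.2) degree by degree. Put the resonant terms in $\mathcal U$, and divide the others by $in\cdot\sqrt K$ to get $f$. By Lemma 6, $\mathcal U$ has no linear part and its quadratic part has harmonic zero. Only the monomials in (5.3) can occur in its cubic part.

Take $K=K^*$. Let $Y=f+U^*=Y_1+Y_2+\cdots$ be the particle displacement, ordered by degree. At first order, $\beta=\sum\omega_j(E_j+\bar E_j)$. Hence $Y_1=\sum G_j$, where $G_j=i\bar E_j$. The chain rule gives
$$\mathcal R^*=\delta\bar Y+\mathcal U(1+\partial\bar Y).$$

We use two identities. First, let $n$ be positive and $\kappa=n\cdot K$. The series $e^{-in\cdot\vartheta}e^{-i\kappa U}\partial S$ has only positive harmonics, so its $\vartheta$-mean is zero. The substitution has Jacobian $1+\partial f$. Therefore
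$$\text{the coefficient of }e^{in\cdot\vartheta}\text{ in }\ e^{-i\kappa Y}(1+\partial Y)\mathcal R^*\ \text{ is zero}. \tag{5.4}$$

Second, (2.2) gives $\operatorname{Re}\big[((\delta+\mathcal U\partial)\mathcal R^*-i)(1+\partial Y)\big]=0$. The quadratic term $\delta^2\bar Y_1\,\partial Y_1=-i|\sum K_jG_j|^2$ is imaginary. So in degree two,
$$\delta^2(Y_2+\bar Y_2)=i\partial(Y_2-\bar Y_2). \tag{5.5}$$

By (5.4), $G_1G_2$ is absent from $\bar Y_2$. By (5.5) it is then absent from $Y_2$. Next, (5.4) shows that $G_3\bar G_1$ has coefficient $\omega_1^3$ in $\delta\bar Y_2$, hence $i\omega_1^3/\omega_2$ in $\bar Y_2$. By (5.5), its coefficient in $Y_2$ is $i\omega_3\omega_1^2/\omega_2$. The same holds with $1$ and $2$ exchanged.

Now apply (5.4) to $G_3\bar G_1\bar G_2$. Several terms do not contribute:

- $\delta\bar Y_3$, because the monomial is resonant;
- products of $Y_1$ and $\bar Y_2$, because $G_1G_2$ is absent from $Y_2$;
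- terms with two factors $Y_1$, or with a factor $|E_l|^2$.

What remains is $\mathcal U+\big((\partial-i\kappa)Y_2\big)\delta\bar Y_1$. The coefficient in $\mathcal U$ is therefore
$$\omega_2^3\,\frac{i\omega_3\omega_1^2}{\omega_2}+\omega_1^3\,\frac{i\omega_3\omega_2^2}{\omega_1}=2i\omega_1^2\omega_2^2\omega_3 .$$
Since $G_3\bar G_1\bar G_2=-i\bar E_3E_1E_2$, this is the first term of (5.3). The second triple is identical. ∎

We write $\mathcal U_0$ for the zero harmonic of $\mathcal U$.

## 6. Construction of a layer

Sections 6 and 7 prove Proposition 3. Constants may depend on $M$, $M'$ and the order of approximation. They do not depend on $\Lambda$, on the given funnel, or on $\lambda\in\mathbb B$.

### 6.1 Scales

On $I=[-\tau,0]$ define
$$\Theta_j(t)=\frac{e^{-\sigma\tau/2}}\sigma+\int_{-\tau}^tc(X_j(s),s)J_j(s)^{-1/2}ds\approx\frac{e^{\sigma t/2}}\sigma,$$
$$\mu_0=\frac{2d}{\Theta_1(0)}\approx\Lambda^{-M},\qquad \mu(t)=\mu_0e^{-\sigma t/2}\lesssim\Lambda^{-40},$$
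$$\nu=\Lambda^{-2},\qquad\varepsilon=\Lambda^{-4},\qquad\ell=\Lambda^{-6},\qquad h=\mu/\nu,\qquad h_0=h(0),\qquad\gamma=(\mu_0/\mu)^3 .$$
The new packets will have wavelength $\mu^2$, period $\mu$, length $\nu\mu$ and steepness at most $\varepsilon\gamma$, up to logarithms.

The new funnel will have rate $\sigma'=1/\nu$, which determines $d'$ and $\tau'$. Put $I'=[-\tau',0]$, and note that $\tau'\approx\nu\log\Lambda$. Let $L=\log(\mu_0^2/d')$. It lies between $(M'-1)\log\Lambda'$ and $M'\log\Lambda'$.

**Notation.** From now on, $f=O(a)$, for a weight $a(t)$, means
$$|(\nu D)^i(\nu\mu\partial_\alpha)^jf|\le C_{ij}(\log\Lambda)^{C_{ij}}a\qquad\text{for all }i,j\ge0 .$$
Thus $\tau$, $1/\sigma$, $Z_\alpha^{\pm1}$ and $c^{\pm1}$ are $O(1)$. By (2.3), $b_\alpha$ and $R_\alpha$ are $O(\Lambda)$. The symbols $\lesssim$ and $\approx$ hide no logarithms.

Let $\Pi$ be a smooth even Fourier cutoff to frequencies $\lesssim1/\ell$, equal to $1$ near zero.

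**Lemma 9.** *If $f=O(a)$, then*
$$\mathcal Hf=O(a),\qquad \partial_\alpha^k\Pi f=O(\ell^{-k}a),\qquad \partial_\alpha^{-1}(1-\Pi)f=O(\ell a).$$

**Proof.** For a Schwartz function $G$, put $G_r=r^{-1}G(\cdot/r)$ and $\tilde G(z)=zG'(z)$. Write $[g]=(g(\alpha)-g(\alpha'))/(\alpha-\alpha')$. Then
$$D(G_r*f)=G_r*(D+b_\alpha)f+\int\tilde G_r(\alpha-\alpha')\,[b]\,f(\alpha')\,d\alpha'.$$
Applying $D$ in both variables to $[g]$ gives $[Dg]-[g][b]$. Repeated differentiation and (2.3) therefore give $G_r*f=O(a)$, uniformly in $r$.

Decompose the three operators dyadically. For $\mathcal H$, there are $\lesssim\log\Lambda$ scales $r\ge\nu\mu_0$. Each smaller scale gains a factor $r/(\nu\mu_0)$ after one integration by parts. The other two bounds follow by scaling and summing a geometric series. ∎

### 6.2 Rays

Define the tube $\mathcal T_j$, with coordinates $(y,t)$, by
$$\alpha=X_j(t)+\frac{\mu_0J_j\Theta_j}{2\omega_j}(1+\sigma\nu y),\qquad |y|\le(\log\Lambda)^2,\quad t\in I. \tag{6.1}$$
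Write $\partial_t^y$ for the time derivative at fixed $y$. On $\mathcal T_j$ put
$$\theta_j^0=-\frac{J_j\Theta_j^2}{4(\alpha-X_j)},\qquad K_j^0=\mu^2\partial_\alpha\theta_j^0=\frac{\omega_j^2e^{-\sigma t}}{J_j(1+\sigma\nu y)^2}\approx1,\qquad v_j=\frac{c\mu}{2\sqrt{K_j^0}} .$$
We have $\alpha-X_j=O(\mu)$ and $\alpha_y\approx\nu\mu$. Direct differentiation gives
$$D\theta_j^0+\frac c\mu\sqrt{K_j^0}=O(\Lambda^2),\qquad \partial_t^y\alpha=b+v_j+O(\Lambda^2\mu^2). \tag{6.2}$$
Indeed, both errors vanish if $c$ is frozen at $X_j$ and $b$ is replaced by its linearization there. It follows that on a tube, $O(\cdot)$ can equally be defined using $\nu\partial_t^y$ and $\partial_y$.

**Lemma 10.**

*(a) The tubes are pairwise disjoint for $t\le-\nu(\log\Lambda)^3$. For later $t$, $K_j^0=\omega_j^2+O(\Lambda^{-1})$.*

*(b) On $I'$, the trajectory $X_0$ lies in every tube. Its coordinate $y_j(t)$ in $\mathcal T_j$ satisfies $y_j=O(1)$, $|y_j|\lesssim\log\Lambda$ and $-\nu\dot y_j\approx1$. Moreover,*
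$$\theta_j^0(X_0(t),t)=-\omega_j\frac{\Theta_1(t)^2}{4d}+O\Big(\frac{\mu_0^{1/4}}{\sigma\mu_0}\Big). \tag{6.3}$$

**Proof.** Let $\Delta$ be the difference between $X_j$ and another trajectory. By (2.3), $|\frac d{dt}\log(|\Delta|/J_j)|\lesssim\Lambda^2|\Delta|$. So on an interval where $|\Delta|\le a\le\Lambda^{-3}$, both $\Delta/J_j$ and the ratio of the two stretch factors are constant up to a factor $1+O(\Lambda^2a)$. By (3.1) and continuity,
$$|\Delta(s)|\approx|\Delta(t)|e^{\sigma(t-s)}$$
as long as the right side stays below $\Lambda^{-4}$ between $t$ and $s$.

Apply this to $X_1$ and $X_j$ on the interval where $e^{\sigma s}\ge\mu_0^{1/2}$. There the integrands of $\Theta_1$ and $\Theta_j$ agree up to a relative error $O(\Lambda^2\mu_0^{1/2})$. Earlier times contribute $\lesssim\mu_0^{1/4}/\sigma$. Hence, on $I'$,
$$\Theta_j=\Theta_1\big(1+O(\mu_0^{1/4})\big),\qquad (X_0-X_j)/J_j=(d/\omega_j)\big(1+O(\Lambda^2\mu_0)\big).$$
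The derivative bounds follow from the differential equations. This proves (6.3), and gives
$$1+\sigma\nu y_j=\Theta_1(0)/\Theta_1(t)+O(\mu_0^{1/4}).$$
Since $\dot\Theta_1/\Theta_1\approx\sigma$, part (b) follows.

Suppose $\mathcal T_i$ and $\mathcal T_j$ meet at time $t$. Then $|X_i-X_j|=O(\Lambda^{-40})$ at that time, so the comparison applies on $[t,0]$. Equate the two expressions (6.1) and divide by $\mu_0J_j/2$. This gives
$$|\omega_i^{-1}-\omega_j^{-1}|\,\big(\Theta_j(0)-\Theta_j(t)\big)\lesssim\nu(\log\Lambda)^2 .$$
Thus $|t|\lesssim\nu(\log\Lambda)^2$. The claim on $K_j^0$ follows from its formula, since $|b_\alpha|+\sigma\lesssim\Lambda$. ∎

### 6.3 The ansatz

Waves $3$ and $6$ are *strong*, with $\varepsilon_j=\varepsilon$. The other four are *weak*, with $\varepsilon_j=(h_0/\varepsilon)^{1/2}\le\varepsilon^2$.

A *profile* is a trigonometric polynomial $\sum f_n(\alpha,t)e^{-in\cdot\vartheta}$ whose degree is bounded independently of $\Lambda$. We require $f_n$ to be supported in the inner half of $\mathcal T_j$ whenever $n_j\ne0$. We write $\langle f\rangle=f_0$.

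A profile is $O(a)$ if every $f_n$ is $O(a)$, and in addition $f_n=O(a\varepsilon_j/\varepsilon)$ whenever $n_j\ne0$. The support condition and these bounds are compatible with products.

As in [Gr], we use real phases and complex amplitudes. Put
$$\gamma_j=\frac{\mu_0^3\sqrt\nu}{\mu^2m\sqrt{v_j\alpha_y}}\approx\gamma,\qquad \Gamma_j(y,t)=\int_{-\tau}^t\frac c{2\mu}(K_j^0)^{5/2}\gamma_j^2\,ds,$$
where the integral is at fixed $y$. Then $\Gamma_j=O(1/(\sigma\mu))$, and $\Gamma_j\approx1/(\sigma\mu_0)$ on $I'$. We take
$$B_j=\gamma_j\big(a_j(y)+\varepsilon_j\hat a_j\big),\qquad \theta_j=\theta_j^0+\varphi_j,\qquad \varphi_j=-|a_j|^2\Gamma_j+\frac{\varepsilon^2}{\sigma\mu}\hat\varphi_j, \tag{6.4}$$
and $K_j=\mu^2\partial_\alpha\theta_j$.

**Envelopes.** Use the line case of Lemma 4, and write
$$v_\lambda(z,t/\nu+L)=\operatorname{Re}\big(c_1(t)e^{-i\kappa_1z}+c_2(t)e^{-i\kappa_2z}\big),\qquad \Phi_*=\frac{\varepsilon^2}{\sigma\mu_0}.$$
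Let $g_3(t)$ be a real unknown on $I'$. Define $a_1,a_2,a_3$ by the following identities at the points $(X_0(t),t)$, $t\in I'$:
$$a_3=\varepsilon\Big(\frac{1+g_3}{\sigma\mu_0\Gamma_3}\Big)^{1/2},\qquad a_1=\varepsilon_1,\qquad \frac{4c\,\omega_1^2\omega_2^2\omega_3\,\gamma_1\gamma_2\gamma_3\,e^{i\Phi_*}}{(\sigma\mu_0\Gamma_3)^{1/2}}\cdot\frac{\bar a_2}{\varepsilon_2}=c_1. \tag{6.5}$$
Define $a_4,a_5,a_6$ in the same way from $c_2$ and an unknown $g_6$.

By Lemma 10(b), this defines $a_j$ on the interval $y_j(I')$. Extend it by a fixed linear extension operator, bounded on every $C^k$ [Se], with support within distance $1$ of that interval. Then $a_j=O(\varepsilon_j)$.

**The perturbation.** Let $U^\flat,S^\flat,\Omega_j$ be the series of Lemma 7, truncated at a large degree $n_0$ and evaluated at these $K_j$ and $B_j$. Truncate the series of Lemma 8 in the same way. On profiles use the derivatives
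$$\mathbf D=D+\frac c\mu\delta,\qquad \boldsymbol\partial=\partial_\alpha+\frac1{\mu^2}\partial .$$
After setting $\vartheta=\theta$, these become $D$ and $\partial_\alpha$, provided that
$$D\theta_j+\frac c\mu\Omega_j=0 . \tag{6.6}$$

Let $U^1=i\sum u_ne^{-in\cdot\vartheta}$ and $S^1=i\sum s_ne^{-in\cdot\vartheta}$ be profiles with only positive harmonics, and with $u_{\mathbf e_j}=0$. Let $F$ and $\zeta_0$ be real functions on $\mathbb T\times I$. Set
$$w=\mu^2Z_\alpha(U^\flat+U^1)+Z_\alpha\mathcal H(\zeta_0/m),\qquad r=\mu^3mc\,(S^\flat+S^1)+r_0,$$
$$r_0=\mathcal H\Big(\tfrac12\langle\operatorname{Im}(w\overline{\mathbf Dw})\rangle-D\partial_\alpha^{-1}(1-\Pi)F\Big),\qquad q(x(\alpha,t),t)=c^2\,\Pi F. \tag{6.7}$$
On $I'$ we also seek a curve $X=X_0+\nu\mu_0\varepsilon^2\hat X$.

The normalized unknowns, in order, are
$$\hat a,\qquad\hat\varphi,\qquad g,\qquad\hat X,\qquad\frac{(U^1,S^1)}{h\varepsilon\gamma},\qquad\frac F{\mu^2\varepsilon\gamma},\qquad\frac{\zeta_0}{\mu^2\varepsilon\gamma}. \tag{6.8}$$
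We assume that the first three are $O(\Lambda^{-1})$ and the others $O(1)$, with $\hat a_j$ supported in the inner half of $\mathcal T_j$.

Then $K_j-K_j^0=O(\varepsilon^2/\nu)$. By Lemma 10(a), the coefficients from Lemma 7 and the matrices $\mathcal L_n^{-1}$ are defined and $O(1)$ wherever they are used. Lemma 9 and $\partial_\alpha D\partial_\alpha^{-1}=D+b_\alpha$ give
$$\partial_\alpha r_0=O(\mu h\varepsilon\gamma),\qquad Dr_0=O(\Lambda^{-2}\mu^2\varepsilon\gamma),\qquad \partial_x^kq=O(\ell^{-k}\mu^2\varepsilon\gamma). \tag{6.9}$$
Consequently, up to errors $O(h\varepsilon\gamma)$,
$$\frac{\mathbf Dw}{\mu cZ_\alpha}=\delta U^\flat,\qquad \frac{\boldsymbol\partial w}{Z_\alpha}=\partial U^\flat,\qquad \frac{\boldsymbol\partial r+R_\alpha w}{\mu mc}=\partial S^\flat . \tag{6.10}$$

Every estimate involving the unknowns comes from products, linear operators and composition with smooth functions. It therefore has a **difference version**: if the unknowns (6.8) change by $O(\Lambda^{-k})$, a term estimated by $O(a)$ changes by $O(\Lambda^{-k}a)$.

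### 6.4 The equations

Write (2.5) and (2.6) with $\mathbf D$ and $\boldsymbol\partial$. Replace $\mathcal G$ by its Taylor polynomial of degree $n_0$ in $w$ and $\boldsymbol\partial w$. Divide the two equations by $\mu mc$ and $\mu^2mc^2$, respectively.

**Nonzero harmonics.** By (6.10), the nonlinear terms equal those of $\mathcal N_1,\mathcal N_2$ at $(U^\flat,S^\flat)$, up to $O(h\varepsilon^2\gamma)$. This error includes the pressure terms, by (2.3) and (6.9). It also includes the term produced by
$$(\mathbf D+b_\alpha)\boldsymbol\partial-\boldsymbol\partial\mathbf D=O(\nu^{-1}\mu^{-2})\cdot\partial_\vartheta .$$
Set aside the $O(\varepsilon^{n_0})$ truncation error from Lemma 7. For positive $n\notin\{\mathbf e_j\}$, the equations become
$$\mathcal L_n\binom{u_n}{s_n}=O(h\varepsilon^2\gamma). \tag{6.11}$$
For $n=\mathbf e_j$, put $\zeta_j=\mu^2mB_j$ and $\psi_j=2v_j\zeta_j$. The equations are
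$$K_js_n+\frac{i\big((D+b_\alpha)\zeta_j+\partial_\alpha\psi_j\big)}{\mu mc}=O(h\varepsilon\varepsilon_j\gamma),\qquad -\sqrt{K_j}\,s_n+\frac{iD\psi_j}{\mu^2mc^2}=O(h\varepsilon\varepsilon_j\gamma). \tag{6.12}$$

Add $\sqrt{K_j}$ times the second equation to the first. This eliminates $s_n$. Up to the same error, it leaves $i/(\mu mc)$ times
$$(D+b_\alpha)\zeta_j+\partial_\alpha\psi_j+\frac{D\psi_j}{2v_j}=\frac2{\sqrt{v_j}}\Big(D+v_j\partial_\alpha+\tfrac12(b+v_j)_\alpha\Big)\big(\sqrt{v_j}\,\zeta_j\big).$$
This is conservation of wave action. By (6.2) and the definition of $\gamma_j$, the combined equation is
$$\frac{2i\mu}c\,\gamma_j\,\partial_t^y(B_j/\gamma_j)=O(h\varepsilon\varepsilon_j\gamma).$$
Integrating from $t=-\tau$, with $\hat a_j=0$ there, puts it in the form
$$\hat a_j=O(\varepsilon/\nu)=O(\Lambda^{-1}). \tag{E1}$$

**Phases.** By (5.1) and (6.2), equation (6.6) reads
$$\partial_t^y\varphi_j+\frac c{2\mu}(K_j^0)^{5/2}|B_j|^2=-\frac c\mu\sum_{l\ne j}T_{jl}|B_l|^2+O\Big(\Lambda^2+\frac{\varepsilon^4}{\nu^2\mu}\Big).$$
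The last term is $O(\Lambda^{-4}\varepsilon^2/\mu)$. By Lemma 10(a), the sum is supported in a time interval of length $O(\nu)$. Its integral is therefore $O(\sigma\nu)\,\varepsilon^2/(\sigma\mu)$, and $\sigma\nu\le\Lambda^{-1}$. Since $\int_{-\tau}^t\mu^{-1}\lesssim1/(\sigma\mu)$, integration gives
$$\hat\varphi_j=-\frac{\sigma\mu}{\varepsilon^2}\int_{-\tau}^t\big(|a_j+\varepsilon_j\hat a_j|^2-|a_j|^2\big)\,\partial_s\Gamma_j\,ds+O(\Lambda^{-1}). \tag{E2}$$

**Resonance.** We require, for $t\in I'$,
$$(\theta_3-\theta_1-\theta_2)(X(t),t)=(\theta_6-\theta_4-\theta_5)(X(t),t)=-\Phi_* . \tag{6.13}$$
Replacing $X$ by $X_0$ changes each phase by $O(\nu\varepsilon^2/\mu_0)=O(\Lambda^{-1}\Phi_*)$. The main terms of (6.3) cancel because $\omega_3=\omega_1+\omega_2$. The error in (6.3), and $|a_j|^2\Gamma_j$ for weak $j$, are also $O(\Lambda^{-1}\Phi_*)$.

By (6.5), $|a_3|^2\Gamma_3=(1+g_3)\Phi_*$ on $X_0$. So (6.13) takes the form
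$$g_3=\frac{\mu_0}\mu(\hat\varphi_3-\hat\varphi_1-\hat\varphi_2)(X_0,t)+O(\Lambda^{-1}), \tag{E3}$$
and likewise for $g_6$.

**Mean particle path.** We require $X(0)=X_0(0)$ and
$$\dot X=(b+\mu c\,\mathcal U_0)(X,t). \tag{6.14}$$
Since $\mathcal U_0=O(\varepsilon^2)$ and $\nu b_\alpha=O(\Lambda^{-1})$, this takes the form
$$\hat X=\frac1\nu\int_0^t\frac{\mu c\,\mathcal U_0}{\mu_0\varepsilon^2}(X_0,s)\,ds+O(\Lambda^{-1}). \tag{E4}$$

**Correctors.** Solving (6.11) and the second equation of (6.12) gives
$$\frac{(U^1,S^1)}{h\varepsilon\gamma}=\Big(0,\ -\sum_j\frac{D\psi_j\,e^{-i\vartheta_j}}{h\varepsilon\gamma\,\mu^2mc^2\sqrt{K_j}}\Big)+O(\varepsilon). \tag{E5}$$
The explicit term is $O(1)$.

**Zero harmonic.** Put $\mathfrak m=\frac12\langle\operatorname{Im}(w\overline{\boldsymbol\partial w})\rangle$. By (6.7), the means of (2.5) and (2.6) vanish if
$$F=\mathfrak m-c^{-2}\big(\operatorname{Re}Dr_0+\langle\mathcal G\rangle\big), \tag{E6}$$
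$$\zeta_0=(1-\Pi)F-\mathfrak m . \tag{E7}$$
By (6.9) and (6.10), all terms on the right, except $(1-\Pi)F$, are $O(\Lambda^{-1}\mu^2\varepsilon\gamma)$.

### 6.5 Solution to any order

The system (E1)–(E7) is triangular up to small terms. It expresses each unknown in (6.8) as a term depending only on *earlier* unknowns, plus a term $O(\Lambda^{-1})$.

Start with all unknowns zero, and update them in order, always using the latest values. Each such sweep preserves the assumed bounds and supports. By the difference estimates, sweep number $k+1$ changes the unknowns by $O(\Lambda^{-k})$. Stop after $n_0$ sweeps.

Only finitely many operations have been performed. So the profiles have bounded degree, the loss of derivatives in each sweep is harmless, and the result is continuous in $\lambda$.

Now set $\vartheta=\theta$. An ordinary derivative in $(\alpha,t)$ costs at most a fixed power of $\Lambda$, independent of $n_0$. Call an error *negligible* if, for any prescribed $k$, its $C^k$ norm is at most $\Lambda^{-k}$ once $n_0$, and then $\Lambda$, are large. We have shown that **(2.5), (2.6), (6.6), (6.13) and (6.14) hold up to negligible errors.**

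## 7. Proof of Proposition 3

### The new state

On the support of a positive harmonic, $n\cdot\partial_\alpha\theta\gtrsim\mu^{-2}$. In its Fourier coefficients at nonnegative frequencies, each integration by parts gains a factor $O(h)$. Therefore:

- $w$ and $r$ are holomorphic up to negligible errors;
- $\operatorname{Re}r$ has negligible mean;
- by (E7), the change in mass is negligible.

Replace $w$ and $r$ by their holomorphic projections. Let $\chi(t)$ rise smoothly from $0$ to $1$ on $[-\tau,-\tau+1/\sigma]$. Let $\phi_\Lambda$ be $\phi$ rescaled to width $\Lambda^{-3M}=(\Lambda')^{-1/100}$. Define
$$(W^\circ)'=W^\circ+\phi_\Lambda*(\chi w).$$
The convolution uses only past times, which gives item 1. The definition of $C_k$ gives $\|(W^\circ)'\|_{C^k}\le C_k(\Lambda')^{k/100}$ for *all* $k\ge1$.

The derivatives of $\chi w$ of order $k$ are $\lesssim\gamma(\Lambda^2\mu^{-2})^k$, up to negligible errors, and $\Lambda^2\mu^{-2}\lesssim\Lambda^{2M+2}$. Since the higher moments of $\phi$ vanish, the mollification changes $\chi w$ negligibly.

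### Items 2–4

For $t\le-\tau+1/\sigma$, we have $\mu\approx\Lambda^{-40}$ and $\gamma\approx\Lambda^{120-3M}$. By (L), the changes in $W,R,A,p$ on this interval have $C^k$ norm $\lesssim\Lambda^{C(k+1)-3M}$, with $C$ absolute. This gives items 2 and 3 there, if $M_*$ is large.

For later times $\chi=1$. By (L) and §6.5, up to negligible errors,
$$W'=W+w,\qquad R'=R+\rho,\qquad p'=p+q,$$
and $b'$ is given by (2.4). The time derivative at fixed $x$ is $D-(\operatorname{Re}R)\partial_x$. So (6.9) and $\mu^2\gamma\le\mu_0^2$ give
$$\|q\|_{C^k}\lesssim\Lambda^{7k-2M}.$$
This proves item 2.

For oscillating functions, write $\tilde O(a)$ for a bound defined like $O(a)$, but with the derivatives $\mu D$ and $\mu^2\partial_\alpha$. By (6.10),
$$\frac{Z'_\alpha}{Z_\alpha}=1+\sum K_jE_j+\tilde O(\varepsilon^2),\qquad \rho=\mu c\bar Z_\alpha\Big(\sum\sqrt{K_j}E_j+\tilde O(\varepsilon^2)\Big), \tag{7.1}$$
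$$b'=b+\mu c\big(\beta+\tilde O(h\varepsilon)\big). \tag{7.2}$$
The material derivative of $R$ changes by $D\rho+(b'-b)R'_\alpha=\tilde O(\varepsilon)$. Together with (2.2) and interpolation for the $C^{1/2}$ norm, this proves item 3. The new state is therefore $\Lambda'$-admissible.

At $t=0$, consider $\alpha=X_0(0)+\mu_0^2z$ with $z$ bounded. The weak amplitudes are $o(\varepsilon)$. For $j=3,6$, the amplitude $B_j$ is constant up to $o(\varepsilon)$, with $|B_j|\approx\varepsilon$, and $\theta_j=\text{const}+\omega_j^2z+o(1)$.

Since $\omega_3\ne\omega_6$, (7.1) gives oscillations $\gtrsim\varepsilon$ in $\arg Z'_\alpha$ and $\gtrsim\mu_0\varepsilon$ in $R'$, on a fixed $z$-interval. The old $Z_\alpha$ and $R$ vary there by only $\lesssim\Lambda\mu_0^2$. This proves item 4.

### The new funnel

On $I'$, near $X$, define $\xi$ and $z$ by
$$\alpha=\xi+\mu^2f,\qquad \xi=X(t)+\mu_0^2z,\qquad |z|\le C_{\rm mod}.$$
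Here $f$ is the truncated series of Lemma 8, with $K,B,\theta$ evaluated at $(\xi,t)$. Then $\alpha_z=\mu_0^2(1+\tilde O(\varepsilon))$.

Write a trajectory of the new state as $\dot\xi=b(\xi,t)+\mu c\,u$. By (6.6),
$$\dot\alpha=b(\xi,t)+\mu c\Big(u\big(1+\partial f+\tilde O(h\varepsilon)\big)+\delta f+\tilde O(h\varepsilon)\Big).$$
On the other hand, $\theta_j(\alpha,t)=\theta_j(\xi,t)+K_jf+\tilde O(h\varepsilon^2)$. So (7.2) gives
$$\dot\alpha=b(\xi,t)+\mu c\big(\beta^*+\tilde O(h\varepsilon)\big).$$
Comparing with (5.2), we find $u=\mathcal U+\tilde O(h\varepsilon)$.

Subtract (6.14) and put $s=t/\nu$. The variation of $b$ between $X$ and $\xi$ contributes $\tilde O(\nu\Lambda)$ to $dz/ds$. The variation of $\mu c\,\mathcal U_0$ contributes $\tilde O(\varepsilon^2)$. Thus
$$\frac{dz}{ds}=\frac\mu{\mu_0}\,\frac c{h_0}(\mathcal U-\mathcal U_0)+\tilde O(\Lambda^{-1}).$$

By Lemma 6, every monomial of $\mathcal U-\mathcal U_0$ is divisible by $E_3\bar E_1\bar E_2$, by $E_6\bar E_4\bar E_5$, or by a conjugate of one of these. These have size $\varepsilon_1\varepsilon_2\varepsilon_3=h_0$. The terms of degree above three therefore contribute $\tilde O(\varepsilon)$.

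For the cubic terms, we have $\mu/\mu_0=1+O(\Lambda^{-1})$ and $K=K^*+O(\Lambda^{-1})$. Since $\omega_3^2-\omega_1^2-\omega_2^2=\kappa_1$, (6.13) gives
$$(\theta_3-\theta_1-\theta_2)(\xi,t)=-\Phi_*+\kappa_1z+\tilde O(\Lambda^{-1}),$$
and likewise for the second triple with $\kappa_2$. Also $\hat a$ and $g$ are $O(\Lambda^{-1})$. So (5.3) and the choice of envelopes (6.5) yield
$$\frac{dz}{ds}=\operatorname{Re}\big(c_1e^{-i\kappa_1z}+c_2e^{-i\kappa_2z}\big)+\tilde O(\Lambda^{-1})=v_\lambda(z,s+L)+\tilde O(\Lambda^{-1}).$$

Apply Lemma 5 with $\Lambda',M',\sigma'$, length $l=\mu_0^2$ and $\mathfrak e=\Lambda^{-1/2}$. For some $\lambda\in\mathbb B$, the new state is a $(\Lambda',M')$-funnel. This proves Proposition 3, and with it Theorem 1. ∎
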